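\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathcal L^d}
\newcommand{\PP}{\mathcal P}
\newcommand{\Id}{\mathbb I}
\newcommand{\fa}{\mathfrak a}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\aff}{aff}
\DeclareMathOperator{\supp}{supp}

\title[Sudakov's theorem and Monge's inequality]{On Sudakov's theorem for costs satisfying Monge's inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Monge problem
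\[
\min\bigg\{\int c(x,T(x))\,d\mu(x):\ T_\#\mu=\nu\bigg\}
\]
in $\R^d$, with $\mu$ absolutely continuous and $\nu$ arbitrary. Sudakov's theorem gives a solution when the cost is a norm, and it is known to extend to convex functions of $y-x$. We show that neither convexity nor translation invariance is needed. A solution exists for every continuous cost $c\geq0$ such that
\[
c(x,y)+c(x',y')\leq c(x,y')+c(x',y)
\]
whenever $x'-x$ is a positive multiple of $y'-y$. No strictness, differentiability or twist is assumed. Conversely, a $C^1$ cost which can be added to every convex cost without destroying the existence of optimal maps must satisfy this inequality. We also solve the Monge problem, between mutually singular measures, for concave functions of an arbitrary norm. This leads to a classification of the nondecreasing $C^2$ functions of a norm for which that problem is always solvable.

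The proofs are based on
\begin{enumerate}
\item the exchange of targets between particles which collide;
\item an area estimate for a suitably chosen optimal plan;
\item the fact that a plan which splits mass can be modified, at no cost, into one with collisions.
\end{enumerate}
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X,Y\subset\R^d$ be Borel sets, let $\mu\in\PP(X)$, $\nu\in\PP(Y)$ with $\mu\ll\LL$, and let $c:X\times Y\to[0,+\infty]$ be lower semicontinuous. We are concerned with the Monge problem
\begin{equation}\label{E_monge}
\min\bigg\{\int c(x,T(x))\,d\mu(x):\ T:X\to Y,\ T_\#\mu=\nu\bigg\}
\end{equation}
and with its relaxation to the set $\Pi(\mu,\nu)$ of transference plans,
\begin{equation}\label{E_kant}
\min\bigg\{\int c\,d\pi:\ \pi\in\Pi(\mu,\nu)\bigg\}.
\end{equation}
\emph{The value of \eqref{E_kant} is always supposed to be finite.} Its minimizers are the optimal plans. By an \emph{optimal map} we mean a Borel map $T$ such that $(\Id\times T)_\#\mu$ is an optimal plan. Such a map solves \eqref{E_monge}.

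The usual sufficient condition for the existence of optimal maps is the twist condition, that is, the injectivity of $y\mapsto\nabla_xc(x,y)$; see \cite{Br,GM} and \cite[Chapter 10]{Vi}. It fails for Monge's original cost $|y-x|$ and for every other norm. For norms Sudakov \cite{Su} proposed to decompose the problem along affine pieces of $\R^d$. His argument had a gap: the conditional measures of $\LL$ on disjoint segments may be Dirac masses, as shown by an example of Alberti, Kirchheim and Preiss reported in \cite{AKP}. Complete proofs were given under various assumptions on the norm and the measures in \cite{EG,CFM,TW,AP,AKP,Ca}, and for all norms by Champion and De Pascale \cite{CDP}. Bianchini and Daneri \cite{BD} then carried out Sudakov's decomposition for all norms. Bardelloni and Bianchini \cite{BB} extended it, together with the existence of optimal maps, to $c(x,y)=h(y-x)$ with $h$ convex and superlinear, and outlined how to allow the value $+\infty$. Kobayashi \cite{Ko} treated a class of distances which includes Hilbert geometries.

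All these results on degenerate costs use the triangle inequality or the convexity of a function of $y-x$. On the line neither is needed. There the monotone rearrangement is optimal for every continuous cost such that
\begin{equation}\label{E_1d}
c(x,y)+c(x',y')\leq c(x,y')+c(x',y)\qquad\text{for }x<x',\ y<y',
\end{equation}
see \cite{CSS}. This inequality was named after Monge by Hoffman \cite{Ho}, and it is the weak Spence--Mirrlees condition of economic theory. The proof rests on the order of $\R$. Our aim is to show that the same inequality, imposed on each pair of parallel lines, is what makes Sudakov's theorem true in every dimension.

\subsection{Monge's inequality in $\R^d$}

We say that $c$ satisfies \emph{Monge's inequality} if, for $x,x'\in X$ and $y,y'\in Y$,
\begin{equation}\tag{M}\label{M}
x'-x=s(y'-y),\ s>0\quad\Longrightarrow\quad c(x,y)+c(x',y')\leq c(x,y')+c(x',y).
\end{equation}
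The premise says that two particles collide if they move in unit time and with constant velocities from $x$ to $y'$ and from $x'$ to $y$. The conclusion says that exchanging their targets does not increase the cost. For a $C^2$ cost on convex open sets, \eqref{M} reads
\begin{equation}\label{E_diff}
\sum_{i,j=1}^d\frac{\partial^2c}{\partial x_i\partial y_j}(x,y)\,u_iu_j\leq0\qquad\text{for all }u\in\R^d.
\end{equation}
The mixed Hessian need not be symmetric, and its rank may vary arbitrarily. Our main result is the following.

\begin{theorem}\label{T_main}
Let $c(x,y)=c_0(x,y)+h(y-x)$, where $c_0:X\times Y\to[0,+\infty)$ is continuous and satisfies \eqref{M}, and $h:\R^d\to[0,+\infty]$ is convex and lower semicontinuous. Let $\mu\ll\LL$. Then the following holds.
\begin{enumerate}
\item There exists an optimal map. Every optimal plan is a narrow limit of plans induced by optimal maps.
\item If $\mu$ and $\nu$ have finite second moments, exactly one optimal plan minimizes $\int|y-x|^2d\pi$ among the optimal plans, and it is induced by a map $T$. If moreover $\mu\leq K\LL$, then
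\[
\big((1-t)\Id+tT\big)_\#\mu\leq K(1-t)^{-d}\LL,\qquad 0<t<1.
\]
\item If $\nu\ll\LL$, there exists an essentially invertible optimal map.
\end{enumerate}
\end{theorem}

The term $h$ only serves to include convex constraints, such as the cone costs of \cite{BD}, since a finite convex function of $y-x$ already satisfies \eqref{M}. For compactly supported measures the sign of $c_0$ is irrelevant.

The convex costs are exactly the translation invariant costs in this class. The class also contains Bregman divergences, integrals of one-dimensional costs satisfying \eqref{E_1d}, and all continuous distances for which segments are geodesics. After a reflection of the target it contains the costs $g(y-x)$ with $g$ convex in some variables and concave in the others. Unlike the twist condition, \eqref{M} is preserved by sums. These examples are checked in Section \ref{S_examples}. In the convex case, the uniqueness in Point (2) was proved in \cite{LMX} for a family of costs which includes the $p$-th powers, $p>1$, of crystalline and planar norms.

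A single cost may have optimal maps without satisfying \eqref{M}. However, among $C^1$ costs, \eqref{M} describes exactly the perturbations under which the convex theory survives.

\begin{theorem}\label{T_converse}
Let $X,Y$ be open and convex, and let $c_0\in C^1(X\times Y)$. The following are equivalent:
\begin{enumerate}
\item $c_0$ satisfies \eqref{M};
\item for every convex $h:\R^d\to[0,+\infty)$ and all compactly supported $\mu\in\PP(X)$, $\nu\in\PP(Y)$ with $\mu\ll\LL$, there is an optimal map for the cost $c_0(x,y)+h(y-x)$.
\end{enumerate}
If (1) fails, then (2) fails with $\mu$ uniform on a ball and $\nu$ the average of two translates of $\mu$.
\end{theorem}

A cost satisfying \eqref{M} has no faces or rays from which a partition could be built. Nevertheless its optimal plans decompose along affine pieces, and the atomic disintegration which invalidated Sudakov's argument does not occur. We write $\pi_x$ for the conditional law of $y$ given $x$ under a plan $\pi$.

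\begin{theorem}\label{T_partition}
Under the assumptions of Theorem \ref{T_main} there is a Borel map $x\mapsto W(x)$, with values in the affine subspaces of $\R^d$, which has the following properties. Let $V(x)$ be the translate of $W(x)$ through $x$, and let $\mu=\int\mu_\fa\,d\eta(\fa)$ be the disintegration of $\mu$ with respect to the map $\fa(x)=(V(x),W(x))$.
\begin{enumerate}
\item Every optimal plan is concentrated on $\{(x,y):y\in W(x)\}$. There is an optimal plan $\pi^*$ with $W(x)=\aff\supp\pi^*_x$ for $\mu$-a.e.\ $x$.
\item For $\eta$-a.e.\ $\fa=(V,W)$, the measure $\mu_\fa$ is concentrated on $V$ and vanishes on every proper affine subspace of $V$. In particular it has no atoms if $\dim V\geq1$.
\end{enumerate}
\end{theorem}

For norms and convex costs, the partitions of \cite{BD,BB} have conditional measures which are absolutely continuous with respect to the Hausdorff measure on each piece. We do not prove this stronger regularity for a general cost satisfying \eqref{M}.

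The method also reaches a classical family of costs outside \eqref{M}. Gangbo and McCann \cite{GM} solved the Monge problem for strictly concave functions of the Euclidean distance; see also \cite{PPS}. If the Euclidean norm is replaced by a norm which is not strictly convex, the cost is neither twisted nor convex. Let $\|\cdot\|$ be a \emph{convex norm}, that is, the Minkowski functional of a compact convex neighborhood of the origin. It need not be symmetric.

\begin{theorem}\label{T_concave}
Let $f:[0,+\infty)\to[0,+\infty]$ be continuous and finite on $(0,+\infty)$. Suppose that on $(0,+\infty)$ it is either concave and nondecreasing, or convex and nonincreasing. Let $\mu\ll\LL$, and assume that $\nu\perp\mu$ or that $f(0)=+\infty$. Then there is an optimal map for the cost $f(\|y-x\|)$.
\end{theorem}

This applies to $\|y-x\|^p$ with $0<p<1$, and to the Coulomb cost $\|y-x\|^{-1}$. Mutual singularity cannot be omitted in general, since for strictly concave costs the common mass of $\mu$ and $\nu$ does not move \cite{GM}. We obtain a classification which depends neither on the norm nor on the dimension.

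\begin{theorem}\label{T_class}
Let $f:[0,+\infty)\to[0,+\infty)$ be continuous, nondecreasing, and of class $C^2$ on $(0,+\infty)$. The cost $f(\|y-x\|)$ has an optimal map for all compactly supported $\mu\ll\LL$ and $\nu\perp\mu$ if and only if $f$ is convex or concave.
\end{theorem}

We outline the proof of the existence results. We select an optimal plan by a secondary cost which strictly penalizes collisions. Suppose that this plan sends mass from a set $A$ to two disjoint sets of targets. We extract two pieces of the plan, both with first marginal a multiple of $\LL\llcorner_A$. Each piece is replaced by an equally cheap plan which, for small times, almost does not compress volume. The two moving copies of $A$ must then overlap, and exchanging targets on the overlap lowers the secondary cost. For Theorem \ref{T_concave} the particles travel with speed inversely proportional to the length of their route. Kantorovich potentials play no role in these arguments.

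Several ingredients are known. Secondary variational problems are used in \cite{AP,AKP,CDP}. Area estimates obtained from atomic targets appear in \cite{Sa,CDP} and, as the cone approximation property, in \cite{Ca,BD}. The contradiction between two disjoint evolutions of one set is due to Gigli \cite{Gi} and to Cavalletti and Huesmann \cite{CH}, for strictly convex functions of the distance on non-branching spaces. The replacement of a piece of a plan by one with controlled density is used in the same field in \cite{CM,Ke}. What we add is the observation that this scheme requires only an inequality at collisions, together with the choice of the motions for which the inequality holds, the affine partition, and the converse statements.

\subsection{Structure of the paper}

Section \ref{S_not} fixes the notation. Section \ref{S_examples} gives examples of costs satisfying \eqref{M}. Section \ref{S_uncross} contains the main argument, in the form of a criterion for general motions of the particles (Theorem \ref{T_criterion}). We apply it to uniform motion in Section \ref{S_main}, where Theorems \ref{T_main} and \ref{T_partition} are proved, and to functions of a norm in Section \ref{S_concave}. In Section \ref{S_rigid} we construct optimal plans which are unique and split mass. They give Theorems \ref{T_converse} and \ref{T_class}, and they show that Theorem \ref{T_main} is false for general lower semicontinuous costs satisfying \eqref{M}. Appendix \ref{A_not} lists the symbols.

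\section{General notations and definitions}\label{S_not}

We write $|\cdot|$ for the Euclidean norm, $\R^+=[0,+\infty)$, $[x,y]$ for a closed segment, $\aff$ for the affine hull and $\Id$ for the identity map.

\subsection{Measures and disintegration}

Apart from multiples of $\LL$, measures are finite, nonnegative and Borel. The restriction of $\sigma$ to $E$ is $\sigma\llcorner_E$. The largest measure below $\sigma_0,\dots,\sigma_k$ is $\bigwedge_j\sigma_j$. Two measures are mutually singular if and only if $\sigma_0\wedge\sigma_1=0$.

If $m$ is a Borel map, the disintegration theorem gives $\pi=\int\pi_w\,d(m_\#\pi)(w)$, where $\pi_w$ is a probability measure concentrated on $m^{-1}(w)$. For a plan $\pi\in\Pi(\mu,\nu)$ we write $\pi=\int\delta_x\otimes\pi_x\,d\mu(x)$ and set
\[
W_\pi(x):=\aff\supp\pi_x .
\]
This is a Borel function of $x$. Indeed $W_\pi(x)=b+Q\R^d$, where $b$ and $Q$ are the mean and the covariance of the probability measure proportional to $e^{-|y|}\pi_x$. The plan $\pi$ is induced by a map if and only if $\dim W_\pi=0$ $\mu$-a.e.

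\subsection{Optimal transportation problems}

We consider plans between any two measures of equal mass. A \emph{secondary cost} is a continuous function $c':X\times Y\to\R$ which is bounded below and integrable with respect to every plan in $\Pi(\mu,\nu)$. Set
\[
J(\pi):=\bigg(\int c\,d\pi,\int c'\,d\pi\bigg),
\]
and compare these pairs in the lexicographic order, which is compatible with addition. A minimizer of $J$ in $\Pi(\mu,\nu)$ is called \emph{$(c,c')$-optimal}. Minimizers exist, because $\Pi(\mu,\nu)$ is narrowly compact and both integrals are lower semicontinuous.

If $\pi$ is $(c,c')$-optimal and $0\leq\gamma\leq\pi$, then $\gamma$ is $(c,c')$-optimal between its own marginals. Otherwise we could improve $\pi$ by replacing $\gamma$.

We also use the stability theorem \cite[Theorem 5.20]{Vi}: for a continuous cost on a product of compact sets, a narrow limit of optimal plans is optimal between the limit marginals.

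\section{Costs satisfying Monge's inequality}\label{S_examples}

Condition \eqref{M} is symmetric in the two variables. It is preserved by sums, positive multiples and pointwise limits, and by the addition of a function $a(x)+b(y)$. Its equivalence with \eqref{E_diff} follows by integrating the mixed Hessian over $[x,x']\times[y,y']$.

\begin{example}[Convex costs]\label{Ex_convex}
Let $c=h(y-x)$, and put $z=y-x$, $u=y'-y$. Then \eqref{M} becomes
\[
h(z)+h(z+(1-s)u)\leq h(z+u)+h(z-su).
\]
The two points on the left lie between the two points on the right and have the same sum. Hence the inequality holds if $h$ is convex. For $s=1$ it is midpoint convexity, so a continuous $h$ which satisfies it is convex.
\end{example}

\begin{example}[Convex--concave costs]
Let $g$ be continuous on $\R^k\times\R^{d-k}$, convex in the first variable and concave in the second. Let $R(u_1,u_2)=(u_1,-u_2)$ and $c(x,y)=g(Ry-x)$. For smooth $g$ the left side of \eqref{E_diff} is
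\[
-D^2g(u,Ru)=-D^2_{11}g(u_1,u_1)+D^2_{22}g(u_2,u_2)\leq0 .
\]
By mollification, $c$ satisfies \eqref{M} for every $g$ as above. Applying Theorem \ref{T_main} to $\mu$ and $R_\#\nu$, we get an optimal map for the cost $g(y-x)$ whenever $\mu\ll\LL$ and both measures have compact support.
\end{example}

\begin{example}[Projective distances]
Let $X=Y$ be convex. Suppose that $c$ satisfies the triangle inequality, and that $c(x,y)=c(x,w)+c(w,y)$ for $w\in[x,y]$. This includes all solutions of Hilbert's fourth problem, symmetric or not. If $x'-x=s(y'-y)$, the point $w=(x+sy')/(1+s)$ belongs to $[x,y']\cap[x',y]$. Therefore
\[
c(x,y)+c(x',y')\leq c(x,w)+c(w,y)+c(x',w)+c(w,y')=c(x,y')+c(x',y).
\]
\end{example}

\begin{example}[Monotone operators and one-dimensional costs]
If $F:\R^d\to\R^d$ is monotone, then $-F(x)\cdot y$ and $-x\cdot F(y)$ satisfy \eqref{M}, by direct substitution. So does the Bregman divergence of any $C^1$ convex function. If $k$ satisfies \eqref{E_1d} and $e\in\R^d$, then $k(e\cdot x,e\cdot y)$ satisfies \eqref{M}, and so does any integral of such costs against a positive measure.
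\end{example}

\section{Uncrossing of transference plans}\label{S_uncross}

\subsection{Interpolations and exchange of targets}

Let $A\subset X$ and $B\subset Y$ be compact.

\begin{definition}\label{D_interp}
An \emph{interpolation} on $A\times B$ is a family of continuous maps $m_t:A\times B\to\R^d$, $0<t<t_0$, for which there are numbers $\delta_t\to0$ and $\theta_t\to1$, as $t\to0$, such that
\begin{align}
|m_t(x,y)-x|&\leq\delta_t&&\text{for all }(x,y)\in A\times B,\label{E_I1}\\
m_t(\cdot,y)_\#(\LL\llcorner_A)&\leq\theta_t\LL&&\text{for all }y\in B.\label{E_I2}
\end{align}
\end{definition}

\begin{definition}\label{D_adm}
A cost $c$ is \emph{uncrossing} for this interpolation if, for all $t$ and all $(x,y),(x',y')\in A\times B$,
\begin{equation}\label{E_uncross}
m_t(x,y)=m_t(x',y')\quad\Longrightarrow\quad c(x,y')+c(x',y)\leq c(x,y)+c(x',y').
\end{equation}
It is \emph{strictly uncrossing} if the inequality is strict whenever $y\neq y'$. The pair $(c,c')$ is \emph{admissible} on $A\times B$ if there is an interpolation for which $c'$ is continuous and strictly uncrossing, and $c$ is the pointwise limit on $A\times B$ of a nondecreasing sequence of real-valued continuous uncrossing costs.
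\end{definition}

If $(c,c')$ is admissible, then $c$ is itself uncrossing. In the next two lemmas we fix an admissible pair on $A\times B$ and its interpolation.

\begin{lemma}\label{L_exchange}
Let $\pi$ be a plan of finite cost, and let $B_0,\dots,B_k\subset B$ be disjoint Borel sets, $k\geq1$. Suppose that for some $t$
\begin{equation}\label{E_overlap}
\sigma:=\bigwedge_{j=0}^k(m_t)_\#(\pi\llcorner_{A\times B_j})\neq0 .
\end{equation}
Then there is a nonzero measure $\Lambda$ on $\prod_j(A\times B_j)$ with the following properties. Write $(x_j,y_j)$ for the $j$-th coordinate, and $\lambda_{ij}$ for the image of $\Lambda$ under $(x_i,y_j)$.
\begin{enumerate}
\item $\Lambda$-a.e.\ the points $m_t(x_j,y_j)$ all coincide, and $\lambda_{jj}\leq\pi\llcorner_{A\times B_j}$.
\item For $i\neq j$, the measure $\pi^{ij}:=\pi-\lambda_{ii}-\lambda_{jj}+\lambda_{ij}+\lambda_{ji}$ is a plan with the same marginals as $\pi$. It satisfies $\pi^{ij}\geq\lambda_{ij}$ and $J(\pi^{ij})<J(\pi)$.
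\end{enumerate}
\end{lemma}

\begin{proof}
Let $\pi_{j,w}$ be the conditional probabilities of $\pi\llcorner_{A\times B_j}$ with respect to $m_t$, and set
\[
\Lambda:=\int\pi_{0,w}\otimes\dots\otimes\pi_{k,w}\,d\sigma(w).
\]
Point (1) holds because $\sigma\leq(m_t)_\#(\pi\llcorner_{A\times B_j})$ for each $j$. Since $B_i\cap B_j=\emptyset$, we have $\lambda_{ii}+\lambda_{jj}\leq\pi$, and so $\pi^{ij}\geq\lambda_{ij}\geq0$. The marginals are unchanged. Integrating \eqref{E_uncross} with respect to $\Lambda$ gives $\int c\,d\pi^{ij}\leq\int c\,d\pi$. As $y_i\neq y_j$, the same integration gives $\int c'\,d\pi^{ij}<\int c'\,d\pi$.
\end{proof}

\subsection{The area estimate}

\begin{lemma}\label{L_area}
Let $\alpha\leq K\LL$ be a measure on $A$ and $\beta$ a measure on $B$, and suppose that $\Pi(\alpha,\beta)$ contains a plan of finite cost. Then some $(c,c')$-optimal plan $\gamma\in\Pi(\alpha,\beta)$ satisfies
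\begin{equation}\label{E_area}
(m_t)_\#\gamma\leq K\theta_t\LL\qquad\text{for all }t\in(0,t_0).
\end{equation}
\end{lemma}

\begin{proof}
Since $m_t$ is continuous, \eqref{E_area} is preserved by narrow limits. Below, limits are taken along subsequences.

{\it Step 1.} Let $\tilde c$ be continuous and strictly uncrossing, and suppose that $\beta$ is concentrated on finitely many points $y_1,\dots,y_N$. Let $\gamma$ be any $\tilde c$-optimal plan, and put
\[
\sigma_j:=(m_t)_\#(\gamma\llcorner_{A\times\{y_j\}}).
\]
By \eqref{E_I2}, $\sigma_j\leq K\theta_t\LL$. By Lemma \ref{L_exchange}, applied to the pair $(\tilde c,\tilde c)$, we have $\sigma_i\wedge\sigma_j=0$ for $i\neq j$. So the $\sigma_j$ are mutually singular, and $\gamma$ satisfies \eqref{E_area}.

{\it Step 2.} Keep $\tilde c$ as in Step 1, and let $\beta$ be arbitrary. Approximate $\beta$ narrowly by finitely supported measures on $B$ of the same mass. By the stability theorem, a limit of the corresponding optimal plans is a $\tilde c$-optimal plan in $\Pi(\alpha,\beta)$. It satisfies \eqref{E_area}.

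{\it Step 3.} Let $c_n\uparrow c$ be as in Definition \ref{D_adm}, and fix $\eps>0$. The cost $c_n+\eps c'$ is continuous and strictly uncrossing. Let $\gamma_n$ be the plan given for it by Step 2, and let $\gamma^\eps$ be a limit of the $\gamma_n$. For $\pi\in\Pi(\alpha,\beta)$ and $l\leq n$,
\[
\int(c_l+\eps c')\,d\gamma_n\leq\int(c_n+\eps c')\,d\gamma_n\leq\int(c+\eps c')\,d\pi .
\]
Letting first $n\to\infty$ and then $l\to\infty$, we obtain
\begin{equation}\label{E_eps}
\int(c+\eps c')\,d\gamma^\eps\leq\int(c+\eps c')\,d\pi .
\end{equation}

{\it Step 4.} Take $\pi$ to be $(c,c')$-optimal in \eqref{E_eps}. Since $\int c\,d\gamma^\eps\geq\int c\,d\pi$, we get
\[
\int c'\,d\gamma^\eps\leq\int c'\,d\pi .
\]
Since $c'$ is bounded on $A\times B$, we also get $\int c\,d\gamma^\eps\leq\int c\,d\pi+O(\eps)$. By lower semicontinuity, a limit $\gamma$ of $\gamma^\eps$ as $\eps\to0$ has $J(\gamma)\leq J(\pi)$. It satisfies \eqref{E_area}.
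\end{proof}

\subsection{From splitting of mass to collisions}

In this subsection we assume that $\mu\ll\LL$, that $c'$ is a secondary cost, and that $\Omega\subset\R^d\times\R^d$ is an open set such that
\begin{itemize}
\item[(H1)] every plan of finite cost in $\Pi(\mu,\nu)$ is concentrated on $\Omega$;
\item[(H2)] $(c,c')$ is admissible on $A\times B$ for all compact $A\subset X$, $B\subset Y$ with $A\times B\subset\Omega$.
\end{itemize}
We call nonempty sets $B_0,\dots,B_k$ \emph{independent} if every choice of points $y_j\in B_j$ is affinely independent. Independent sets are disjoint.

\begin{proposition}\label{P_cross}
Let $\pi\in\Pi(\mu,\nu)$ have finite cost, and let $k\geq1$. Let $E\subset X$ be a Borel set with $\mu(E)>0$ on which $\dim W_\pi\geq k$. Then there exist a compact set $A\subset E$, independent compact sets $B_0,\dots,B_k\subset Y$ with $A\times B_j\subset\Omega$, and a plan $\hat\pi\in\Pi(\mu,\nu)$ such that $J(\hat\pi)\leq J(\pi)$ and
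\[
\bigwedge_{j=0}^k(m_t)_\#(\hat\pi\llcorner_{A\times B_j})\neq0\qquad\text{for all small }t>0.
\]
Here $m_t$ is the interpolation given by \textup{(H2)} on $A\times\bigcup_jB_j$.
\end{proposition}

\begin{proof}
{\it Step 1.} For $\mu$-a.e.\ $x\in E$ the measure $\pi_x$ is concentrated on the open set $\{y:(x,y)\in\Omega\}$. This set therefore contains $k+1$ affinely independent points of $\supp\pi_x$. Hence there are closed balls $U\ni x$ and $U_0,\dots,U_k$, with rational centers and radii, such that the $U_j$ are independent, $U\times U_j\subset\Omega$ and $\pi_x(U_j)>0$. There are countably many choices of balls, so one of them works for all $x$ in a subset of $E$ of positive $\mu$-measure.

Let $Y_n\subset Y$ be increasing compact sets with $\nu(Y\setminus Y_n)\to0$, and put $B_j:=U_j\cap Y_n$. For $n$ large, $\min_j\pi_x(B_j)>0$ on a subset of $E\cap U$ of positive $\mu$-measure. Let $\rho$ be the density of $\mu$. By inner regularity there are $\kappa>0$ and a compact set $A\subset E\cap U$ such that
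\[
\LL(A)>0,\qquad \rho(x)\pi_x(B_j)\geq\kappa\quad\text{for }x\in A,\ j=0,\dots,k.
\]

{\it Step 2.} Define
\[
\pi_j:=\frac{\kappa}{\rho(x)\pi_x(B_j)}\,\pi\llcorner_{A\times B_j}.
\]
Then $\sum_j\pi_j\leq\pi$, and each $\pi_j$ has first marginal $\kappa\LL\llcorner_A$. Let $\gamma_j$ be the plan given by Lemma \ref{L_area} for the marginals of $\pi_j$, with $K=\kappa$. It is concentrated on $A\times B_j$, and $J(\gamma_j)\leq J(\pi_j)$. Thus
\[
\hat\pi:=\pi+\sum_{j=0}^k(\gamma_j-\pi_j)
\]
belongs to $\Pi(\mu,\nu)$, and it satisfies $J(\hat\pi)\leq J(\pi)$ and $\hat\pi\llcorner_{A\times B_j}\geq\gamma_j$.

{\it Step 3.} Set
\[
A_t:=\{w:\dist(w,A)\leq\delta_t\},\qquad\tau:=\kappa\theta_t\LL\llcorner_{A_t},\qquad\sigma_j:=(m_t)_\#\gamma_j .
\]
By \eqref{E_I1} and \eqref{E_area}, $\sigma_j\leq\tau$. Consequently
\[
\bigwedge_j\sigma_j\geq\tau-\sum_j(\tau-\sigma_j).
\]
Each $\sigma_j$ has mass $\kappa\LL(A)$. Since $A$ is compact, the mass of $\tau$ tends to $\kappa\LL(A)$ as $t\to0$. So the total mass of the right side tends to $\kappa\LL(A)>0$.
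\end{proof}

\begin{theorem}\label{T_criterion}
Let $\mu\ll\LL$, and assume \textup{(H1)} and \textup{(H2)}. Then there is exactly one $(c,c')$-optimal plan in $\Pi(\mu,\nu)$, and it is induced by a map.
\end{theorem}

\begin{proof}
Suppose that a $(c,c')$-optimal plan $\pi$ is not induced by a map. Then Proposition \ref{P_cross} applies with $k=1$. Applying Lemma \ref{L_exchange} to $\hat\pi$, we find a plan with
\[
J(\hat\pi^{01})<J(\hat\pi)\leq J(\pi),
\]
which is impossible. So every $(c,c')$-optimal plan is induced by a map. The average of two such plans is again $(c,c')$-optimal, hence induced by a map, and this forces the two plans to coincide.
\end{proof}

\section{Proof of Theorems \ref{T_main} and \ref{T_partition}}\label{S_main}

We take $\Omega=\R^d\times\R^d$ and, on every product of compact sets,
\begin{equation}\label{E_linear}
m_t(x,y):=(1-t)x+ty,\qquad\theta_t:=(1-t)^{-d},\qquad0<t<1.
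\end{equation}
This is an interpolation, and $m_t(x,y)=m_t(x',y')$ means
\begin{equation}\label{E_collide}
x'-x=\frac t{1-t}\,(y-y').
\end{equation}
Applying \eqref{M} to the pairs $(x,y')$ and $(x',y)$, we see that a cost satisfying \eqref{M} is uncrossing.

The functions $h_n(z):=\inf_w\{h(w)+n|z-w|\}$ are convex and Lipschitz, and they increase to $h$. By Example \ref{Ex_convex}, the costs $c_0(x,y)+h_n(y-x)$ are continuous and uncrossing, and they increase to $c$.

We use the secondary costs
\[
c'_1(x,y):=-\sum_{i=1}^d\arctan x_i\,\arctan y_i,\qquad c'_2(x,y):=|y-x|^2 .
\]
The first is bounded. The second is a secondary cost when $\mu$ and $\nu$ have finite second moments. For these costs, the left side of the inequality in \eqref{E_uncross} minus its right side is respectively
\[
\sum_{i=1}^d(\arctan x_i'-\arctan x_i)(\arctan y_i'-\arctan y_i),\qquad2(x'-x)\cdot(y'-y).
\]
Both quantities are negative if \eqref{E_collide} holds and $y\neq y'$. Hence (H1) and (H2) hold for $(c,c'_1)$ and for $(c,c'_2)$.

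\begin{proof}[Proof of Theorem \ref{T_main}]
(1) Theorem \ref{T_criterion}, applied with $c'_1$, gives an optimal map.

Let $\pi$ be any optimal plan. Partition $X$ into countably many Borel sets $X_i$ of diameter at most $\eps$. On each $X_i$ of positive measure, choose an optimal map between the marginals of $\pi\llcorner_{X_i\times Y}$. Together these maps form a map $T_\eps$ which transports $\mu$ to $\nu$ at a cost not larger than that of $\pi$. So $T_\eps$ is optimal. Let $\varphi$ be bounded and $1$-Lipschitz. Replacing $x\in X_i$ by a fixed point of $X_i$ in both integrals, we get
\[
\bigg|\int\varphi\,d\pi-\int\varphi(x,T_\eps(x))\,d\mu(x)\bigg|\leq2\eps .
\]

(2) The first assertion is Theorem \ref{T_criterion} with $c'_2$. By Lusin's theorem there are increasing compact sets $A_n\subset X$, with $\mu(A_n)\to1$, on which $T$ is continuous. The plan $(\Id\times T)_\#(\mu\llcorner_{A_n})$ is concentrated on the compact set $A_n\times T(A_n)$. It is $(c,c'_2)$-optimal between its marginals, and it is the only such plan by Theorem \ref{T_criterion}. Hence it is the plan of Lemma \ref{L_area}, and it satisfies \eqref{E_area}. Let $n\to\infty$.

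(3) The assumptions and the cost $c'_1$ are symmetric in $x$ and $y$. If $\nu\ll\LL$, the $(c,c'_1)$-optimal plan is therefore also induced by a map from $Y$ to $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T_partition}]
{\it Step 1.} Choose a sequence of optimal plans $\pi^n$ along which $\int\dim W_{\pi}\,d\mu$ tends to its supremum over the optimal plans. The plan $\pi^*:=\sum_{n\geq1}2^{-n}\pi^n$ is optimal, and $W_{\pi^*}\supset W_{\pi^n}$ $\mu$-a.e. So $\pi^*$ attains the supremum. Set $W:=W_{\pi^*}$.

If $\pi$ is optimal, so is $\gamma=(\pi+\pi^*)/2$. The subspace $W_\gamma$ contains both $W$ and $W_\pi$ $\mu$-a.e., and by maximality it equals $W$ $\mu$-a.e. This proves Point (1).

{\it Step 2.} Let $k\geq1$, and let $E\subset\{\dim W=k\}$ be a Borel set with $\mu(E)>0$. We claim that $E$ contains $k+1$ affinely independent points at which $\fa$ takes the same value.

Apply Proposition \ref{P_cross} to $\pi^*$ and $E$, and then Lemma \ref{L_exchange} to $\hat\pi$. The plans $\hat\pi$ and $\hat\pi^{ij}$ have $c$-cost at most that of $\pi^*$, so they are optimal. We have $\lambda_{ii}\leq\hat\pi$, and $\lambda_{ij}\leq\hat\pi^{ij}$ for $i\neq j$. By Step 1, $\Lambda$-a.e.\ point satisfies
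\[
y_j\in W(x_i)\qquad\text{for all }i,j\in\{0,\dots,k\}.
\]
Fix such a point at which the $m_t(x_j,y_j)$ coincide. The points $y_j$ are affinely independent and $\dim W(x_i)=k$. Therefore
\[
W(x_i)=\aff\{y_0,\dots,y_k\}\qquad\text{for all }i .
\]
By \eqref{E_collide}, $x_i-x_0=\frac t{1-t}(y_0-y_i)$. So the points $x_i\in E$ are affinely independent and lie in one translate of this subspace. The claim follows.

{\it Step 3.} Since $x\in V(x)$, the measure $\mu_\fa$ is concentrated on $V$ for $\eta$-a.e.\ $\fa=(V,W)$. Consider the Borel set of pairs $(\fa,H)$ such that $H$ is a proper affine subspace of $V$ and $\mu_\fa(H)>0$. Suppose that its projection on the first factor is not $\eta$-negligible. By von Neumann's selection theorem \cite[Theorem 5.5.2]{Sr}, it contains the graph of a Borel map $\fa\mapsto H(\fa)$ defined on a Borel set $\mathfrak A$ with $\eta(\mathfrak A)>0$. We may suppose that $\dim V$ equals a constant $k\geq1$ on $\mathfrak A$. The set
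\[
E:=\{x:\ \fa(x)\in\mathfrak A,\ x\in H(\fa(x))\}
\]
has positive $\mu$-measure. It meets each level set of $\fa$ inside an affine subspace of dimension less than $k$. This contradicts Step 2.
\end{proof}

\section{Proof of Theorem \ref{T_concave}}\label{S_concave}

Put $\varsigma=1$ in the concave case and $\varsigma=-1$ in the convex case. Then $\varsigma f$ is concave and nondecreasing on $(0,+\infty)$. Let $\Omega=\{x\neq y\}$. Either of the assumptions $\nu\perp\mu$ and $f(0)=+\infty$ gives (H1).

Let $\omega(x,y)$ be the angle between the vectors $(x,1)$ and $(y,1)$ of $\R^{d+1}$. This is the distance of the open hemisphere, read through the central projection. Thus $\omega$ is a bounded continuous distance on $\R^d$, and
\begin{equation}\label{E_omega}
\omega(x,y)=\omega(x,p)+\omega(p,y)\quad\Longleftrightarrow\quad p\in[x,y].
\end{equation}
Let $g(r)=r/(1+r)$, which is bounded, increasing and strictly concave. We use the secondary cost
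\[
c'(x,y):=\varsigma\big(\omega(x,y)+g(\|y-x\|)\big).
\]
By Theorem \ref{T_criterion}, it is enough to verify (H2). Let $A,B$ be disjoint compact sets, and let $r_0>0$ be the minimum of $\|y-x\|$ on $A\times B$. The cost $f(\|y-x\|)$ is continuous and finite there. Define
\[
m_t(x,y):=x+\varsigma t\,\frac{y-x}{\|y-x\|^2},\qquad0<t<r_0^2/2 .
\]

{\it Step 1.} We check that $m_t$ is an interpolation. Condition \eqref{E_I1} is clear. Fix $y$ and write $y-x=rw$ with $\|w\|=1$. Then
\[
y-m_t(x,y)=R(r)w,\qquad R(r):=r-\varsigma t/r .
\]
For $r\geq r_0$, both $R'(r)$ and $R(r)/r$ are at least $1-t/r_0^2$. In the coordinates $(r,w)$ the Lebesgue measure is the product of $r^{d-1}dr$ and a measure on the unit sphere of $\|\cdot\|$. Hence $m_t(\cdot,y)$ is injective on $A$, and it multiplies volumes by at least $(1-t/r_0^2)^d$. This gives \eqref{E_I2} with $\theta_t=(1-t/r_0^2)^{-d}$.

{\it Step 2.} Suppose that $m_t(x,y)=m_t(x',y')=p$. Write $y-x=rw$ and $y'-x'=r'w'$ as above. By symmetry assume $r\leq r'$, and put
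\[
a:=\frac tr-\frac t{r'},\qquad\text{so that}\qquad0\leq a\leq\frac{r'-r}2,\quad a<r .
\]
Note that $a>0$ if $r<r'$. Let $F$ be concave and nondecreasing on $(0,+\infty)$.

If $\varsigma=1$, then $p\in[x,y]\cap[x',y']$. The triangle inequality through $p$ gives
\[
\|y-x'\|\leq\Big(r-\frac tr\Big)+\frac t{r'}=r-a,\qquad\|y'-x\|\leq r'+a .
\]
Therefore
\[
F(\|y-x'\|)+F(\|y'-x\|)\leq F(r-a)+F(r'+a)\leq F(r)+F(r').
\]

If $\varsigma=-1$, then $x\in[p,y]$ and $x'\in[p,y']$. Now
\[
\|y-x'\|\geq\|y-p\|-\|x'-p\|=r+a,\qquad\|y'-x\|\geq r'-a .
\]
Therefore
\[
F(\|y-x'\|)+F(\|y'-x\|)\geq F(r+a)+F(r'-a)\geq F(r)+F(r').
\]

In both cases $\varsigma F(\|y-x\|)$ is uncrossing. The choice $F=\varsigma f$ shows that $c$ is uncrossing. For $F=g$ the inequality is strict unless $r=r'$.

{\it Step 3.} If $\varsigma=1$, we add the inequalities
\[
\omega(x,y')\leq\omega(x,p)+\omega(p,y'),\qquad\omega(x',y)\leq\omega(x',p)+\omega(p,y).
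\]
If $\varsigma=-1$, we add the inequalities
\[
\omega(x,y')\geq\omega(p,y')-\omega(p,x),\qquad\omega(x',y)\geq\omega(p,y)-\omega(p,x').
\]
In both cases the right sides sum to $\omega(x,y)+\omega(x',y')$, by \eqref{E_omega}. So $\varsigma\omega$ is uncrossing. Equality requires $p\in[x,y']$ in the first case and $x\in[p,y']$ in the second. Since $\varsigma(p-x)$ and $y'-p$ are positive multiples of $w$ and $w'$, either condition forces $w=w'$.

It follows that $c'$ is uncrossing, and that equality holds only if $r=r'$ and $w=w'$. In that case $y=p+R(r)w=y'$. Thus $c'$ is strictly uncrossing, and (H2) holds. \qed

\section{Proof of Theorems \ref{T_converse} and \ref{T_class}}\label{S_rigid}

The necessity statements are based on the following elementary lemma.

\begin{lemma}\label{L_rigid}
Let $c$ be continuous and finite, and let $U\subset X$ be a closed ball. Let $\phi:U\to\R$ and $T_0,T_1:U\to Y$ be continuous, with $T_0(x)\neq T_1(x)$ for all $x$. Suppose that, for all $x\in U$ and $i=0,1$, the point $x$ is the only minimizer on $U$ of $c(\cdot,T_i(x))-\phi$. If $\mu$ is uniform on $U$ and
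\[
\nu=\tfrac12\big((T_0)_\#\mu+(T_1)_\#\mu\big),
\]
then there is no optimal map from $\mu$ to $\nu$.
\end{lemma}

\begin{proof}
For $y\in T_0(U)\cup T_1(U)$, let $S(y)$ be the unique minimizer of $c(\cdot,y)-\phi$ on $U$, and let $\psi(y)$ be the minimum. Both are continuous in $y$. Every $\gamma\in\Pi(\mu,\nu)$ satisfies
\[
\int c\,d\gamma\geq\int\phi\,d\mu+\int\psi\,d\nu .
\]
Equality holds if and only if $x=S(y)$ $\gamma$-a.e., that is, $\gamma=(S\times\Id)_\#\nu$. The plan $\frac12\sum_i(\Id\times T_i)_\#\mu$ has this property. So it is the only optimal plan, and it is not induced by a map.
\end{proof}

\subsection{Proof of Theorem \ref{T_converse}}

The implication (1)$\Rightarrow$(2) follows from Theorem \ref{T_main}, after restricting $c_0$ to the supports and adding a constant.

Suppose that (1) fails. Then for some $y_0,y_1\in Y$ the function $c_0(\cdot,y_1)-c_0(\cdot,y_0)$ is not nonincreasing in the direction $u:=y_1-y_0$. By the mean value theorem there is $\bar x\in X$ such that the vectors $q_i:=\nabla_xc_0(\bar x,y_i)$ satisfy
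\[
b\cdot u>0,\qquad\text{where }b:=(q_1-q_0)/2 .
\]
Choose $\eps>0$ with $\eps|u|<b\cdot u$, and $N>|b|+\eps$. Put $z_i:=y_i-\bar x$, and define
\[
h(z):=N\dist(z,[z_0,z_1]),\qquad T_i(x):=x+z_i,\qquad\phi(x):=\tfrac12(q_0+q_1)\cdot x .
\]
Let $c(x,y)=c_0(x,y)+h(y-x)$. Let $U\subset X$ be a closed ball centered at $\bar x$, so small that $U+z_i\subset Y$ and $|\nabla_xc_0-q_i|\leq\eps$ on $U\times(U+z_i)$.

Let $x\neq x'$ belong to $U$, and let $y=T_i(x)$. Set $v=x'-x$ if $i=1$, and $v=x-x'$ if $i=0$. The segment $[z_0,z_1]$ is contained in $z_0+\R^+u$ and in $z_1-\R^+u$. Hence $h(y-x')\geq N\dist(v,\R^+u)$, while $h(y-x)=0$. Write $v=su+e$ with $s\geq0$ and $|e|=\dist(v,\R^+u)$. Then
\begin{align*}
\big(c(x',y)-\phi(x')\big)-\big(c(x,y)-\phi(x)\big)&\geq b\cdot v-\eps|v|+N|e|\\
&\geq s(b\cdot u-\eps|u|)+(N-|b|-\eps)|e|>0 .
\end{align*}
By Lemma \ref{L_rigid}, (2) fails. \qed

\subsection{Proof of Theorem \ref{T_class}}

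If $f$ is convex, then $f(\|\cdot\|)$ is convex and Theorem \ref{T_main} applies. If $f$ is concave, Theorem \ref{T_concave} applies.

Suppose that $f$ is neither convex nor concave. Then the $C^1$ function $f'\geq0$ is not monotone, so there is a nondegenerate interval of values which it takes at least twice. By Sard's theorem one of these values is a regular value $\lambda>0$. Thus there are distinct $r_0,r_1>0$ with $f'(r_i)=\lambda$ and $f''(r_i)\neq0$.

Choose disjoint compact intervals $I_i\subset(0,+\infty)$, centered at $r_i$, on which $f'>0$ and $f''\neq0$. Fix $L>\max_{I_0\cup I_1}|f''|$. For small $\xi$, let $R_i(\xi)\in I_i$ be the solution of
\[
f'(R_i(\xi))=\lambda+L\xi .
\]
Let $w$ be a point of maximal Euclidean length in the unit ball of $\|\cdot\|$, and put $\ell(z):=z\cdot w/|w|^2$. Then $\ell(z)\leq\|z\|$, with equality exactly on $\R^+w$. Define
\[
T_i(x):=x+R_i(\ell(x))\,w,\qquad\phi(x):=-\lambda\ell(x)-\tfrac L2\ell(x)^2 .
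\]
Let $U$ be a closed ball centered at the origin, so small that $\ell(T_i(x)-x')\in I_i$ for all $x,x'\in U$. In particular $T_i(U)\cap U=\emptyset$.

Fix $x\in U$ and $y=T_i(x)$. For $x'\in U$ and $\xi=\ell(x')$ we have
\[
f(\|y-x'\|)-\phi(x')\geq f(\ell(y)-\xi)+\lambda\xi+\tfrac L2\xi^2 .
\]
Since $f'>0$ on $I_i$, equality holds exactly when $y-x'\in\R^+w$. By the choice of $L$, the right side is a strictly convex function of $\xi\in\ell(U)$. By the definition of $R_i$, its derivative vanishes at $\xi=\ell(x)$. Hence $x'$ minimizes the left side if and only if $\ell(x')=\ell(x)$ and $y-x'\in\R^+w$, that is, if and only if $x'=x$. Lemma \ref{L_rigid} gives measures with disjoint compact supports for which there is no optimal map. \qed

\begin{remark}
Theorem \ref{T_main} does not extend to all lower semicontinuous costs satisfying \eqref{M}. The example in \cite{AKP} provides a Borel set of positive measure in $\R^3$ and, through each of its points, an open segment. The segments depend on the point in a Borel way and are pairwise disjoint. By Lusin's theorem there are a compact set $A$ of positive measure and a continuous nonvanishing field $e$ on $A$ such that the segments $[x,x+2e(x)]$, $x\in A$, are pairwise disjoint.

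Let $T_j(x)=x+je(x)$ for $j=1,2$. Let $c$ be $0$ on the graphs of $T_1$ and $T_2$, and $+\infty$ elsewhere. This cost is lower semicontinuous. If the premise of \eqref{M} holds and the right side of its inequality is finite, then $[x,y']$ meets $[x',y]$, and so $x=x'$. Hence $c$ satisfies \eqref{M}.

Let $\mu$ be uniform on $A$, and let $\nu$ be the average of $(T_1)_\#\mu$ and $(T_2)_\#\mu$. Each target can be reached from only one source. So there is only one plan of finite cost, and it splits mass. The continuity of $c_0$ on the whole of $X\times Y$ rules out this configuration, because it allows the approximation by atomic targets in Lemma \ref{L_area}.
\end{remark}

\appendix
\section{Notation}\label{A_not}

\begin{tabbing}
\hspace{3cm}\=\kill
$\LL$, $\PP(X)$ \> Lebesgue measure, Borel probability measures on $X$\\
$|\cdot|$, $\|\cdot\|$ \> Euclidean norm, convex norm\\
$\Pi(\mu,\nu)$ \> transference plans with marginals $\mu$ and $\nu$\\
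$\bigwedge_j\sigma_j$ \> largest measure below all the $\sigma_j$\\
$\pi_x$, $W_\pi(x)$ \> conditional law of the target, affine hull of its support\\
$c'$, $J$ \> secondary cost, lexicographic cost of a plan\\
$m_t$, $\delta_t$, $\theta_t$ \> interpolation and its constants, Definition \ref{D_interp}\\
$\pi^{ij}$ \> plan obtained by exchanging targets, Lemma \ref{L_exchange}\\
$\fa=(V,W)$ \> pair of parallel affine subspaces, Theorem \ref{T_partition}
\end{tabbing}

\end{document}
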